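# Optimal Ramanujan and Selberg bounds for cusp forms on symplectic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal exponent in the generalized Ramanujan problem for the cuspidal spectrum of $\mathrm{Sp}_{2n}$, for every $n\ge2$ and every number field. It is $\lfloor n/2\rfloor$ if the field has a real place, and $\lfloor\sqrt{2n+1}\rfloor-1$ otherwise. The smaller exponent is also optimal for Maass cusp forms over any number field. When $2n-1$ is not a square, we find the optimal bound for the whole vector of exponents, and the smallest cuspidal Laplace eigenvalue among congruence quotients of Siegel space.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and put $N=2n+1$. An irreducible spherical representation $\pi_v$ of $\mathrm{Sp}_{2n}(F_v)$ is a subquotient of a principal series induced from $(|\cdot|_v^{z_1},\dots,|\cdot|_v^{z_n})$. Let $\nu(\pi_v)=(\nu_1\ge\dots\ge\nu_n)$ be the list of the $|\mathrm{Re}\,z_i|$. For decreasing sequences, $\nu\preceq\nu'$ means that every partial sum of $\nu$ is at most the corresponding partial sum of $\nu'$.

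Cusp forms on $\mathrm{Sp}_{2n}$ need not be tempered. The generalized Ramanujan problem [Sa], in the form studied by Jiang and Liu [JL], asks for the least $\theta(n,F)$ such that $\nu_1(\pi_v)\le\theta(n,F)$ for all cuspidal $\pi$ and all unramified $v$. Its archimedean counterpart is Selberg's eigenvalue problem for Siegel modular varieties.

### Previous results

The best bounds I know in the literature are linear in $n$.

- Duke, Howe and Li [DHL] bounded Hecke eigenvalues using the non-singularity of cusp forms.
- By Kudla and Rallis [KR], a factor $(\chi,b)$ of the Arthur parameter of a cusp form, with $\chi$ a character, has $b\le n+1$. Jiang and Wu [JW] and Wu [W1, W2] refined this result and extended it to other groups.
- Jiang and Liu [JL, §5] proved $\theta(n,F)\le n/2$ for even $n$. The examples of [PSR] attain this bound. They require an anisotropic quadratic form of dimension $n$, hence a real place if $n>4$. For odd $n$, the same argument and the known bounds for $\mathrm{GL}_2$ give $(n-1)/2+7/64$.
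- For totally imaginary $F$ and odd $n\ge5$, Jiang and Liu proved $\theta(n,F)\le(n-1)/2$. They asked whether this is sharp, and how to construct extremal cusp forms.

### New results

Let $Y(b)=\{\frac{b-1}2,\frac{b-3}2,\dots,-\frac{b-1}2\}$. For a partition $\mu$ of $N$, let $\nu(\mu)$ consist of the $n$ largest elements of the multiset $Y(\mu)=\bigcup_iY(\mu_i)$.

Write any integer $M\ge1$ as $t^2+q$ with $t=\lfloor\sqrt M\rfloor$. Define the partition
$$\kappa_M=(2t-1,2t-3,\dots,3,1)\ \cup\ \begin{cases}\varnothing&q=0,\\ (q)&q\text{ odd},\\ (q-1,1)&q>0\text{ even}.\end{cases}$$
A part of $\kappa_N$ occurs three times exactly when $2n-1$ is a square. In that case let $\kappa_N'$ be obtained by replacing $(1,1,1)$ with $(2,1)$. This changes one zero entry of $\nu(\kappa_N)$ to $\frac12$.

**Theorem A.** *Let $F$ be any number field.*

1. *Let $\pi$ be a cuspidal representation of $\mathrm{Sp}_{2n}(\mathbb A)$ that is spherical at every real place. This is no condition if $F$ is totally imaginary. Let $v$ be any place where $\pi_v$ is spherical. If $2n-1$ is not a square, then $\nu(\pi_v)\preceq\nu(\kappa_N)$. If $2n-1$ is a square, then $\nu(\pi_v)\preceq\nu(\kappa_N')$.*
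2. *For every $n\ge1$ and every finite set $T$ of places containing the archimedean ones, there is a cuspidal $\pi$ that is spherical with $z=\nu(\kappa_N)$ at every $v\in T$.*

**Theorem B.** *Suppose $F$ has a real place and $n\ge2$. Put $\kappa^{\mathbb R}=(n+1,n-1,1)$ for even $n$, and $\kappa^{\mathbb R}=(n,n,1)$ for odd $n$. Every spherical component of every cuspidal $\pi$ satisfies $\nu(\pi_v)\preceq\nu(\kappa^{\mathbb R})$. For some cuspidal $\pi$, equality holds at almost all $v$.*

**Corollary C.** *For all $n\ge2$,*
$$\theta(n,F)=\begin{cases}\lfloor n/2\rfloor&\text{if $F$ has a real place},\\ \lfloor\sqrt{2n+1}\rfloor-1&\text{if $F$ is totally imaginary}.\end{cases}$$

In particular, the bound $(n-1)/2$ of [JL] is sharp for $n=5$ and for no larger odd $n$.

Give the Siegel space $\mathbb H_n$ the metric $\mathrm{tr}(Y^{-1}dZ\,Y^{-1}d\bar Z)$. Let $\lambda_n$ be the infimum of the Laplace eigenvalues of cusp forms on $\Gamma\backslash\mathbb H_n$, over all congruence subgroups $\Gamma\subset\mathrm{Sp}_{2n}(\mathbb Z)$.

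**Corollary D.** *Put $\Lambda_n=\frac1{96}\big(N^3-\sum_{b\in\kappa_N}b^3\big)$. If $2n-1$ is not a square, then $\lambda_n=\Lambda_n$, and the infimum is attained. Otherwise $\Lambda_n-\frac1{16}\le\lambda_n\le\Lambda_n$.*

For example, $\lambda_6=21$, $\lambda_7=129/4$ and $\lambda_8=46$. The linear bound of Theorem B gives only the lower bounds $18$, $28$ and $40$.

Theorem A is the main result; Theorem B is a short complement to [KR] and [JL]. When $2n-1$ is a square I do not close the remaining gap in Theorem A and Corollary D. For $n=1$, that gap is the classical Ramanujan–Selberg conjecture.

### Method

Wu [W1], following Mœglin [M1], constrains a factor $(\chi,b)$ through the Eisenstein series with cuspidal datum $\chi\otimes\pi$ and its pole at $s=(b+1)/2$. We use the same Eisenstein series for an arbitrary factor $(\tau,b)$, but at $s=(b-1)/2$.

The ratio of $L$-functions in the constant term has a second pole at this point, unless a central value vanishes. The Eisenstein series cannot have this pole, so some place must cancel it. We show that cancellation is impossible when the smaller factors of the parameter have too little total dimension.

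We use Arthur's classification [Ar] throughout. The results left pending there are supplied by [AGIKMS] and the preprint [HD].

## 2. The gap theorem

By [Ar, Theorem 1.5.2], a discrete automorphic representation $\pi$ has a parameter $\psi=\boxplus_i(\tau_i,b_i)$ with the following properties.

- The pairs $(\tau_i,b_i)$ are distinct, $\tau_i$ is self-dual cuspidal on $\mathrm{GL}_{d_i}$, and $\sum d_ib_i=N$.
- $\tau_i$ is orthogonal if $b_i$ is odd. It is symplectic, so $d_i$ is even, if $b_i$ is even.
- Each $\pi_v$ belongs to the packet $\Pi_{\psi_v}$.

Let $\mu(\psi)$ be the partition with $d_i$ parts equal to $b_i$, for each $i$.

Let $\alpha_i$ be the largest integer with $\alpha_i\le\min(d_i,b_i)$ and $\alpha_i\equiv b_i\pmod2$. Put
$$I_i=\Big[\tfrac{b_i-\alpha_i}2,\ \tfrac{b_i+\alpha_i}2-1\Big].$$
A *gap* is an integer $c\ge0$ that lies in no $I_i$ and lies below some $I_i$.

**Theorem 2.1.** *Let $\pi$ be cuspidal and spherical at every real place. Then every gap $c$ satisfies*
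$$\sum_{i:\ I_i<c}d_ib_i\ \ge\ (c+1)^2. \tag{G}$$

Sections 3–5 prove this. Write $\phi_{\psi_v}$ for the $L$-parameter associated with $\psi_v$. We record a standard fact.

**Lemma 2.2.** *If $\pi_v$ is spherical, its $L$-parameter is $\phi_{\psi_v}$. In particular every $\tau_{i,v}$ is spherical.*

*Proof.* Let $|\phi|$ be the Euclidean length of the Langlands exponent of $\phi$. It is at most the length of the real part of the infinitesimal character, with equality for spherical parameters.

Expand the character identities defining $\Pi_{\psi_v}$ in standard characters, as in [Ar, §2.2 and the proof of Proposition 7.4.1]. This shows that $\pi_v$ is a constituent of a standard representation whose parameter $\phi$ has the infinitesimal character of $\phi_{\psi_v}$. Moreover, either $\phi=\phi_{\psi_v}$ or $|\phi|<|\phi_{\psi_v}|$. A constituent other than the Langlands quotient has strictly shorter exponent. Since $\pi_v$ has the greatest possible length, its parameter is $\phi_{\psi_v}$. ∎

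## 3. A Jacquet module at finite places

In this section the field is $p$-adic, and $\psi$ is a local component of a global parameter. It is a sum of terms $\rho\boxtimes S_a\boxtimes S_b$, where Arthur's $\mathrm{SL}_2$ acts on $S_b$. A term has *good parity* if it is orthogonal. In that case either $a\equiv b\pmod 2$, or $\rho$ is symplectic and so $\dim\rho\ge2$.

**Proposition 3.1.** *Let $\psi=\psi^{\rm lo}\oplus\psi^{\rm hi}$ with both summands orthogonal, and let $c\ge0$ be an integer. Assume:*

1. *all terms of $\psi^{\rm hi}$ have $b\ge2$, and those of good parity have $b-a\ge2c+2$;*
2. *the good parity terms of $\psi^{\rm lo}$ with $a<b$ have $a+b\le2c$;*
3. *$\dim\psi^{\rm lo}<(c+1)^2$.*

*Let $\sigma$ be the irreducible generic representation with the cuspidal support of*
$$\mathop{\times}_{\rho\boxtimes S_a\boxtimes S_b\subset\psi^{\rm hi}}\mathrm{St}(\rho,a)|\det|^{-(b-1)/2},$$
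*where terms are counted with multiplicity. Then every $\pi\in\Pi_\psi$ has a Jacquet module with a subquotient $\sigma\otimes\pi'$.*

### 3.1. Known results on packets

Fix a self-dual supercuspidal $\rho$. Let $D_x$ take the cofactor of $\rho|\det|^x$ in the semisimplified Jacquet module. For a word $w=(x_1,\dots,x_k)$ put $D_w=D_{x_k}\circ\dots\circ D_{x_1}$. A representation *has the word* $w$ if $D_w$ does not annihilate it. The following facts are due to Mœglin, Xu and Atobe.

**(P1)** Each member of $\Pi_\psi$ is irreducibly induced from a member of the good parity packet and from Speh representations, one for each dual pair of the remaining terms. See [HJLLZ, Theorem 4.3].

Now let $\psi$ have good parity, and let $\hat\psi$ be obtained by exchanging the two copies of $\mathrm{SL}_2$.

**(P2)** Aubert duality maps $\Pi_\psi$ onto $\Pi_{\hat\psi}$ [Xu, Appendix A]. It exchanges $D_x$ and $D_{-x}$.

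To a term $\rho\boxtimes S_{a_i}\boxtimes S_{b_i}$ of $\psi$ attach the segment
$$[B_i,A_i]=\Big[\tfrac{b_i-a_i}2,\ \tfrac{b_i+a_i}2-1\Big].$$
These are Atobe's segments for $\hat\psi$. For each $\rho$, order them by increasing $B_i$, breaking ties by decreasing $A_i$. Put $\epsilon=0$ if the $B_i$ are integers, and $\epsilon=1$ otherwise.

**(P3)** The members of $\Pi_{\hat\psi}$ are the nonzero representations $\pi(\mathcal E)$ [At, Theorem 1.2]. Here $\mathcal E$ attaches to each segment an integer $e_i\equiv a_i\pmod2$ with $|e_i|\le a_i$. There is one sign condition, which involves only the $a_i$ and $e_i$. In Atobe's coordinates, $e_i=(-1)^{a_1+\dots+a_{i-1}}\eta_i(a_i-2l_i)$.

**(P4)** $D_x^k\pi(\mathcal E)=0$ unless at least $k$ segments have $B_i=x$ [Xu, Proposition 8.3].

**(P5)** Translate the last $r$ segments upward by $0\ll T_1\ll\dots\ll T_r$. By its construction [At, §3.2], $\pi(\mathcal E)$ is recovered by lowering these segments again, one at a time, starting with the first. Lowering $[B+T,A+T]$ to $[B,A]$ applies $D_w$, where
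$$w=(B+T,\dots,A+T;\ \dots;\ B+1,\dots,A+1).$$

Two adjacent nested segments can be *swapped*. Their integers change by
$$e_{\rm inner}\mapsto-e_{\rm inner},\qquad e_{\rm outer}\mapsto e_{\rm outer}+2e_{\rm inner}.$$
A *rearrangement* is the result of a succession of swaps. Put $d(i,j)=|A_i-A_j|+|B_i-B_j|$, so that $d(i,j)\ge|b_i-b_j|$. Call a sequence *good* if, in every rearrangement, all adjacent pairs satisfy
$$|e_i+e_{i+1}|\le d(i,i+1). \tag{1}$$
Inequality (1) implies that $|e_i|\le a_i$ persists under swaps.

**(P6)** $\pi(\mathcal E)\neq0$ if and only if, for each $\rho$, the sequence is good and each index $i$ satisfies a condition $(\star)$ [At, Theorems 1.3 and 1.4]. This condition involves only the first $i$ terms. It is automatic if $B_i\ge0$, and it implies $|e_i|\le b_i+\epsilon$. If $\pi(\mathcal E)\ne0$, a rearrangement depends only on its final order.

For the formulation (1) and the last assertion see [BS, Lemmas A.1 and A.2], whose integers are $(-1)^{i-1}e_i$.

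### 3.2. Lowering the high segments

Put $p_i=e_1+\dots+e_i$ and $m_i=p_{i-1}+p_i$. Then (1) reads $|m_{i+1}-m_i|\le d(i,i+1)$. A swap is an involution. It reflects $m_{\rm inner}$ about $m_{\rm outer}$, and leaves $m$ unchanged for every other segment, including the outer one.

Call $i$ *leading* if $A_i\ge A_h$ for all $h<i$. We repeatedly use the following move.

**(M)** Given $i>1$, let $h<i$ be the last index at which $A_h=\max_{k<i}A_k$. Then $h$ is leading and contains all segments between $h$ and $i$. So it can be moved to position $i-1$ without changing $m_h$, $m_i$ or $e_i$.

**Lemma 3.2.** *Let a good sequence satisfy $|e_1|\le b_1+\gamma$ in every rearrangement. Then in every rearrangement,*
$$|m_i|\le b_i+\gamma\quad\text{if $i$ is leading},\qquad\quad p_i^2\le\sum_{h\le i}a_h(b_h+\gamma)\quad\text{for all }i.$$

*Proof.* We prove the first inequality by induction on $i$. The case $i=1$ is the hypothesis. For $i>1$, apply (M). If $B_i\le B_h$, then $i$ contains $h$; swap them and use induction. Otherwise $d(h,i)=b_i-b_h$, so
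$$|m_i|\le|m_h|+b_i-b_h\le b_i+\gamma.$$

For the second inequality, rearrange the first $i$ terms so that the last is leading. This preserves $p_i$. Then $p_i^2-p_{i-1}^2=e_im_i\le a_i(b_i+\gamma)$, and induction applies. ∎

Assume the hypotheses of Proposition 3.1. Call a segment *low* or *high* according to the summand it comes from. High segments have $B\ge c+1$. Low segments have $B<c$: if $a<b$ this follows from hypothesis 2, and otherwise $B\le0$ while hypothesis 3 forces $c\ge1$. So the low segments come first.

Let $\mathcal E^-$ be obtained from $\mathcal E$ by translating all high $\rho$-segments by $-1$.

**Lemma 3.3.** *If $\pi(\mathcal E)\neq0$, then $\pi(\mathcal E^-)\neq0$.*

*Proof.* The sign condition and $(\star)$ still hold, so we must prove goodness. The low sequence and the translated high sequence are each good. In this proof, $b_i$ refers to the translated segments.

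*Step 1: the high sequence.* We have $|e_i|\le a_i\le b_i-2c$. By Lemma 3.2, every rearrangement of the high sequence, taken by itself, satisfies
$$|m_i^{\rm hi}|\le b_i-2c\qquad\text{for leading }i. \tag{2}$$

*Step 2: the low sequence.* We claim that every rearrangement of the low sequence satisfies
$$|e_j|+b_j\le2c\qquad\text{for all }j. \tag{3}$$

First, Lemma 3.2 applies with $\gamma=\epsilon$. Indeed, sort a rearrangement back to the original order. Its first segment passes only segments that contain it, so its $|e|$ does not change. Condition $(\star)$ then gives $|e_1|\le b_1+\epsilon$.

If $a_j<b_j$, then (3) follows from hypothesis 2. Otherwise put $\beta=b_j+\epsilon$ and $u=|e_j|$. Both are at most $a_j$ and congruent to $a_j$ modulo 2.

If $j$ is not leading, apply (M) and move $h$ past $j$. This preserves $u$. Repeating, we may assume that $j$ is leading. Then $|m_j|\le\beta$, so
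$$2|p_{j-1}|=|m_j-e_j|\ge u-\beta.$$
If $u\le\beta$, then $(\frac{u+\beta}2)^2\le\beta^2\le a_j\beta$. If $u>\beta$, use $(\frac{u+\beta}2)^2=(\frac{u-\beta}2)^2+u\beta$. In both cases
$$\Big(\frac{u+\beta}2\Big)^2\le p_{j-1}^2+a_j\beta\le\sum_{h\text{ low}}a_h(b_h+\epsilon)\le\dim\psi^{\rm lo}<(c+1)^2.$$
The third inequality uses $\dim\rho\ge2$ when $\epsilon=1$. Since $u+\beta$ is even, (3) follows.

*Step 3: mixing.* In a swap of a low and a high segment, the low one is the outer one. Such a swap preserves the following quantities:

- the numbers $m_j$ for low $j$;
- the numbers $(-1)^{k(i)}e_i$ for high $i$, where $k(i)$ counts the low segments after $i$.

A swap of two low segments, or of two high segments, acts on these quantities just as in the corresponding separate sequence. Thus every rearrangement arises by first rearranging the two sequences separately and then making mixed swaps. In particular, (1) holds for adjacent segments of the same kind.

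Consider an adjacent mixed pair. A swap preserves both sides of (1), so we may assume that the low segment $j$ immediately precedes the high segment $i$. Undo the mixed swaps to the left of $i$. This preserves $m_i$ and $m_j$, and gives
$$m_i-m_j=e_j^{\rm lo}\pm m_i^{\rm hi},$$
where the right side is computed in the two separate sequences.

If $i$ is leading in the high sequence, then (2) and (3) give $|m_i-m_j|\le b_i-b_j\le d(i,j)$.

Otherwise take $h$ as in (M) for the high sequence. Then $h$ contains $i$. Also $j$ contains $h$, because $h$ stood before $j$. By (M) and (1), we have $|m_i^{\rm hi}|\le|m_h^{\rm hi}|+d(h,i)$. Hence
$$|m_i-m_j|\le b_h-b_j+d(h,i)\le d(j,h)+d(h,i)=d(j,i).\qquad∎$$

### 3.3. The Jacquet module

Let $[B_j,A_j]$, for $1\le j\le r$, be the high $\rho$-segments of $\mathcal E$. Let $\Omega$ be their multiset union, written as a nondecreasing word.

**Lemma 3.4.** *If $\pi(\mathcal E)\ne0$, then $D_\Omega\pi(\mathcal E)$ contains $\pi(\mathcal E^-)$.*

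*Proof.* Translate the high segments by $0\ll T_1\ll\dots\ll T_r$, obtaining a representation $\pi_0$. Let $R_j$ be the word with rows $(B_j+t,\dots,A_j+t)$ for $t=T_j,\dots,0$. Let $R_j'$ omit the last row, and put $\pi_j=D_{R_j}\pi_{j-1}$. By (P5),
$$\pi_r=\pi(\mathcal E^-),\qquad D_{R_1'\cdots R_r'}\pi_0=\pi(\mathcal E).$$
By Lemma 3.3, all the $\pi_j$ are nonzero members of packets.

Write $\Delta[x,y]$ for the essentially discrete series with word $(x,x-1,\dots,y)$. Let $\Sigma_j$ be the Speh representation that is the socle of
$$\Delta[B_j+T_j,B_j]\times\dots\times\Delta[A_j+T_j,A_j].$$
It has the word $R_j$. We recall Mœglin's argument that $\pi_{j-1}\hookrightarrow\Sigma_j\rtimes\pi_j$.

The Jacquet module of $\pi_{j-1}$ has an irreducible quotient $\xi\otimes\pi''$ in which $\xi$ has the cuspidal support of $R_j$. By (P4), every word of $\xi$ begins with $B_j+T_j$, and none begins with that letter twice. By the derivative formula for general linear groups [Mí], the segments of $\xi$ form a Young diagram. A Young diagram is determined by its contents. So $\xi=\Sigma_j$, and then $\pi''=\pi_j$.

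Let $\mathfrak m$ consist of all the $\Delta[x+T_j,x]$ with $x\in[B_j,A_j]$. In the given order their centres increase. So their product has the unique irreducible subrepresentation $L(\mathfrak m)$. By the embeddings above and Frobenius reciprocity, a Jacquet module of $\pi_0$ contains $L(\mathfrak m)\otimes\pi(\mathcal E^-)$.

Let $\mathfrak m'$ be obtained by deleting the smallest letter of every segment. Apply the Zelevinsky involution to Zelevinsky's theorem on highest derivatives [Z, Theorem 8.1]. It says that $L(\mathfrak m)$ has the word $w\Omega$ for every full word $w$ of $L(\mathfrak m')$.

Finally, $L(\mathfrak m')$ embeds in the product of the shortened Speh representations, so it has the word $R_1'\cdots R_r'$. The lemma follows. ∎

*Proof of Proposition 3.1.* Suppose first that $\psi$ has good parity. Apply Lemma 3.4 to $\hat\pi$, for each $\rho$ in turn. By (P2), $\pi$ has a word with the support of $\sigma$ whose exponents are nonincreasing for each $\rho$. An irreducible representation of a general linear group with such a word is generic. This proves the good parity case.

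In general use (P1). A high Speh factor has a Jacquet module containing
$$\delta|\det|^{-(b-1)/2}\otimes u\otimes\delta|\det|^{(b-1)/2},\qquad\delta=\mathrm{St}(\rho,a).$$
By the geometric lemma, it contributes $(\delta\times\delta^\vee)|\det|^{-(b-1)/2}$ to the general linear part of a Jacquet module of $\pi$. A product of generic representations has a generic constituent, and here that constituent is $\sigma$. ∎

## 4. Poles of local intertwining operators

Fix a real $s_0$. Write $\mathrm{pol}$ for the order of the pole at $s_0$, counted negatively for a zero. Let
$$M(s):\tau|\det|^s\rtimes\pi\longrightarrow\tau^\vee|\det|^{-s}\rtimes\pi$$
be the unnormalized standard intertwining operator.

**Lemma 4.1.** *Over a $p$-adic field, let $\tau$ and $\sigma$ be irreducible generic representations of $\mathrm{GL}_d$ and $\mathrm{GL}_k$. If a Jacquet module of $\pi$ has a subquotient $\sigma\otimes\pi'$, then*
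$$\mathrm{pol}\,M(s)\ge\mathrm{pol}\,\gamma(s,\tau\times\sigma)^{-1}.$$

*Proof.* Let $P$ and $Q$ be the standard parabolic subgroups of $\mathrm{Sp}_{2n+2d}$ with Levi factors $\mathrm{GL}_d\times\mathrm{Sp}_{2n}$ and $L=\mathrm{GL}_{d+k}\times\mathrm{Sp}_{2n-2k}$. Denote their unipotent radicals by $N_P$ and $N_Q$.

Realize $M(s)$ as integration over $N_P$, on the representation induced from $\tau^\vee|\det|^{-s}\otimes\pi$ along the opposite parabolic $\bar P$. Let $\mathrm{pr}:\pi\to r(\pi)$ be the projection to the Jacquet module. For a flat section $f_s$ supported in the open set $\bar PQ$, put
$$\Phi_s(l)=\delta_Q(l)^{-1/2}\int_{N_P\cap N_Q}(1\otimes\mathrm{pr})f_s(ul)\,du,\qquad l\in L.$$
The integrand has compact support. So $\Phi_s$ is an entire section of
$$\mathrm{Ind}_{\bar P\cap L}^L\big(\tau^\vee|\det|^{-s}\otimes r(\pi)\big).$$
By the open orbit case of the geometric lemma, every vector of this representation at $s_0$ is some $\Phi_{s_0}$.

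Let $M^L(s)$ be integration over $N_P\cap L$. Since $N_P=(N_P\cap N_Q)(N_P\cap L)$, we have
$$(1\otimes\mathrm{pr})\big(M(s)f_s(1)\big)=M^L(s)\Phi_s(1),$$
first for large $\mathrm{Re}\,s$ and then by continuation. The leading Laurent coefficient of $M^L$ is a nonzero intertwining map, so its composite with evaluation at $1$ is nonzero. Hence $\mathrm{pol}\,M\ge\mathrm{pol}\,M^L$.

Passing to a subquotient of $r(\pi)$ cannot increase the pole order. So $\mathrm{pol}\,M^L$ is at least the pole order of
$$\sigma\times\tau^\vee|\det|^{-s}\longrightarrow\tau^\vee|\det|^{-s}\times\sigma.$$
By [Sh], this operator multiplies Jacquet's Whittaker functional by $\pm\gamma(s,\tau\times\sigma)^{-1}$. These functionals are entire and nowhere zero, which proves the lemma. ∎

For an $L$-parameter $\phi$, put
$$r(s,\phi)=\frac{L(s,\tau\times\phi)\,L(2s,\tau,\wedge^2)}{L(s+1,\tau\times\phi)\,L(2s+1,\tau,\wedge^2)}.$$

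**Lemma 4.2.** *Let $v$ be complex, let $\pi\in\Pi_{\psi_v}$, and let $\tau$ be unitary and generic. Let $s_0=(b-1)/2$ with $b$ an integer, and suppose that no $b_i$ equals $b-2$. Then $\mathrm{pol}\,M(s)\ge\mathrm{pol}\,r(s,\phi_{\psi_v})$.*

*Proof.* Write $[p,q]$ for the character $z^p\bar z^q$. It has $L(s)/L(s+1)=2\pi/(s+\max(p,q))$.

Standard operators act on the lowest $K$-type of a complex principal series by the product of these ratios, up to a nonzero constant [Du]. That $K$-type occurs in $\tau|\det|^s\rtimes\pi$ [MR, Lemme 2.3]. So $\mathrm{pol}\,M\ge\mathrm{pol}\,r(s,\phi_\pi)$.

By [MR], complex packets are irreducibly induced from Barbasch–Vogan packets, whose parameters are explicit ([MR, §7]; see also [Ba, §2]). The description is as follows. The parameter $\phi_\pi$ is obtained from $\phi_{\psi_v}$ by disjoint replacements
$$\{[x,x]\}_{|x|\le h}\cup\{[x,x]\}_{|x|\le h-1}\ \rightsquigarrow\ \{[x,x-1],[x-1,x]\}_{1-h\le x\le h},$$
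where $x$ and $h$ are integers and $2h-1$ is one of the $b_i$.

This also holds if some $\tau_{i,v}$ is not tempered. To see this, write $\psi_v=\psi'\oplus\psi_{\rm bounded}\oplus\psi'^\vee$, choosing $\psi'$ so that every $[p,q]$ in $\phi_{\psi'}$ has $\mathrm{Re}\,p\in(0,\frac12)+\mathbb Z$. The product of characters of general linear groups attached to $\psi'$ is irreducible, because it is a factor of a product of Stein complementary series. The further induction to the symplectic group is irreducible, because no root in its unipotent radical is integral [MR, Lemme 2.3].

Now take a character $[p,q]$ in the parameter of $\tau$. A replacement preserves the multiset of first coordinates and the multiset of second coordinates. If $p\ne q$, it therefore leaves the contribution to $r$ unchanged. If $p=q$, it multiplies that contribution by
$$\frac{s+p-h}{s+p+h}.$$
Since $|\mathrm{Re}\,p|<\frac12$, this vanishes at $s_0$ only if $s_0=h$. That would mean $2h-1=b-2$, which is excluded. ∎

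## 5. Proof of Theorem 2.1

Suppose a gap $c$ violates (G). Let $H=\{i:I_i>c\}$ and $s_i=(b_i-1)/2$. Then $b_i\ge2c+3$ for $i\in H$, and $b_i\le2c-1$ for $i\notin H$.

Among the factors indexed by $H$, choose $(\tau,b)$ with $b$ minimal. Put $s_0=(b-1)/2\ge1$. Consider the Eisenstein series with cuspidal datum $\tau|\det|^s\otimes\pi$. Its constant term is $f_s+M(s)f_s$.

**The operator $M(s)$ has no pole at $s_0$.** Otherwise the Eisenstein series would have a nonzero square-integrable residue [MW, IV.3]. The Arthur parameter of this residue would give the isobaric sum attached to $\psi$, with $\tau|\det|^{s_0}$ and $\tau|\det|^{-s_0}$ added.

Let $m(x)$ be the multiplicity of $\tau|\det|^x$ in an isobaric sum. It is determined by the unramified components [JS]. For a discrete parameter, $m(s_0)-m(s_0+1)$ counts the factors equal to $(\tau,b)$, so it is at most $1$. For the residue it would be $2$.

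**The operator $M(s)$ has a pole at $s_0$.** Let $S$ be the finite set of finite places where $\pi$ is ramified. For $v\notin S$ we have
$$\mathrm{pol}\,M_v\ge\mathrm{pol}\,r(s,\phi_{\psi_v}).$$
At complex places this is Lemma 4.2. At the other places it follows from Lemma 2.2 and the Gindikin–Karpelevich formula. This is the only use of the hypothesis at real places.

For $v\in S$, split $\psi_v$ according to $H$. A good parity term $\rho\boxtimes S_a\boxtimes S_{b_i}$ coming from the $i$th factor has $a\le d_i$. It has $a\le d_i-1$ if $a\not\equiv b_i\pmod 2$. Hence $a\le\alpha_i$ whenever $a\le b_i$. The latter condition is automatic for $i\in H$, since then $d_i<b_i$.

So the hypotheses of Proposition 3.1 hold. Gamma factors depend only on cuspidal supports, and Lemma 4.1 gives
$$\mathrm{pol}\,M_v\ge\mathrm{pol}\prod_{i\in H}\gamma(s-s_i,\tau_v\times\tau_{i,v})^{-1}.$$

Let $L^S$ omit only the factors in $S$. The product of the $r(s,\phi_{\psi_v})$ over $v\notin S$ telescopes to
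$$\prod_i\frac{L^S(s-s_i,\tau\times\tau_i)}{L^S(s+s_i+1,\tau\times\tau_i)}\cdot\frac{L^S(2s,\tau,\wedge^2)}{L^S(2s+1,\tau,\wedge^2)}.$$
Apply the functional equation for each $i\in H$. It follows that $\mathrm{pol}\,M$ is at least the pole order of
$$\frac{\prod_{i\in H}L^S(1+s_i-s,\tau\times\tau_i)\ \prod_{i\notin H}L^S(s-s_i,\tau\times\tau_i)}{\prod_iL^S(s+s_i+1,\tau\times\tau_i)}\cdot\frac{L^S(2s,\tau,\wedge^2)}{L^S(2s+1,\tau,\wedge^2)}.$$

At $s_0$, the denominators and the exterior square factors have arguments at least $2$. They are therefore finite and nonzero. The remaining factors have arguments at least $1$, where Rankin–Selberg $L$-functions do not vanish. The factor indexed by $(\tau,b)$ is $L^S(1+s_0-s,\tau\times\tau)$, which has a pole.

Thus $M(s)$ has a pole at $s_0$, a contradiction. ∎

## 6. From gaps to bounds

**Lemma 6.1.** *If every gap satisfies (G), then $\mu(\psi)\preceq\kappa_N$.*

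*Proof.* Call a partition *full* if its set of parts is $\{1,3,\dots,2k-1\}$ for some $k$.

Every full partition $\lambda$ of $M$ satisfies $\lambda\preceq\kappa:=\kappa_M$. Otherwise let $k$ be the first index at which the partial sum of $\lambda$ is larger. By parity, it is larger by at least $2$, and $\lambda_k\ge\kappa_k+2$, where $\kappa_k$ here denotes the $k$th part. The later parts of $\lambda$ then sum to at least $\kappa_k+(\kappa_k-2)+\dots+1$. The later parts of $\kappa$ sum to at most this number plus $1$. This contradicts the equality of the totals.

Next, the partition $(b_i^{d_i})$ is dominated by one whose set of parts is $\{2x+1:x\in I_i\cap\mathbb Z\}$. To obtain it, replace $\alpha_i$ copies of $b_i$ by
$$b_i+\alpha_i-1,\ b_i+\alpha_i-3,\ \dots,\ b_i-\alpha_i+1.$$
If $b_i$ is odd, keep the remaining copies. If $b_i$ is even, replace them in pairs by $(b_i+1,b_i-1)$.

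We now induct on the number of pairs $(d_i,b_i)$, allowing any total. If there is no gap, the union of these partitions is full, and we are done.

Otherwise let $c$ be the largest gap. The pairs below $c$ again satisfy (G), and their total $M$ is at least $(c+1)^2$. By induction their partition is dominated by $\kappa_M$, which contains $1,3,\dots,2c+1$. The union of $\kappa_M$ with the partitions constructed for the pairs above $c$ is full, and it dominates $\mu(\psi)$. ∎

The next lemma absorbs the possible failure of the Ramanujan conjecture for the $\tau_i$.

**Lemma 6.2.** *Let $\mu(\psi)\preceq\kappa$. Assume that $\kappa$ has distinct parts, or that its parts are odd and occur at most twice each. If $\pi_v$ is spherical, then $\nu(\pi_v)\preceq\nu(\kappa)$.*

*Proof.* To *spread* a maximal string $(b^m)$ in a partition, replace $\lfloor m/2\rfloor$ pairs $(b,b)$ by $(b+1,b-1)$. First spread all even strings of $\mu(\psi)$. In the resulting partition, whose parts are odd, spread all strings of length at least $3$. Call the result $\mu''$.

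We check that each operation preserves domination by $\kappa$. At each stage the spread strings remain in order, so we can treat them separately.

Let the string occupy positions $p+1,\dots,p+m$. Let $E_j\ge0$ be the difference between the $(p+j)$th partial sums of $\kappa$ and of the partition. The increments $E_j-E_{j-1}=\kappa_{p+j}-b$ are nonincreasing. We need $E_j\ge\min(j,m-j)$. Failure forces $\kappa_{p+j}=\kappa_{p+j+1}=b$.

This is impossible if $\kappa$ has distinct parts, or if $\kappa$ has odd parts and $b$ is even. In the remaining case $b$ is odd, $m\ge3$, and $\kappa$ has no third part equal to $b$. If $j\ge2$, then $E_j\ge2(j-1)\ge j$. If $j=1$, then $E_1=E_2>E_3\ge0$. So failure never occurs, and $\mu''\preceq\kappa$.

Let $Y=\{0,\pm\mathrm{Re}\,z_1,\dots,\pm\mathrm{Re}\,z_n\}$. By Lemma 2.2, $Y$ is the union of the sets $y+Y(b_i)$, where $y$ runs over the exponents of $\tau_{i,v}$. These exponents are symmetric about $0$ and satisfy $|y|<\frac12$. If $b_i$ is odd and $d_i\le2$, they vanish, because $\tau_i$ is then a character or dihedral.

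Let $\varphi$ be a convex function, and put $\Phi(b)=\sum_{x\in Y(b)}\varphi(x)$. The function
$$y\longmapsto\sum_{x\in Y(b)}\big(\varphi(x+y)+\varphi(x-y)\big)$$
is nondecreasing for $y\ge0$. It equals $2\Phi(b)$ at $0$ and $\Phi(b+1)+\Phi(b-1)$ at $\frac12$. In particular $\Phi$ is convex. Together with Karamata's inequality, this gives
$$\sum_Y\varphi\ \le\sum_{Y(\mu'')}\varphi\ \le\sum_{Y(\kappa)}\varphi. \tag{4}$$
Taking $\varphi(x)=\max(x-\nu_k(\kappa),0)$ gives the required inequality for the $k$th partial sums. ∎

**Proof of Theorem A(1).** Combine Theorem 2.1 with Lemmas 6.1 and 6.2. Use $\kappa=\kappa_N$ if $2n-1$ is not a square. Otherwise use $\kappa=\kappa_N'$, which has distinct parts and dominates $\kappa_N$. ∎

**Proof of the bound in Theorem B.** If $d_i\ge2$, then $b_i\le n$. If $d_i=1$, then $b_i$ is odd and at most $n+1$ ([KR]; see [JL, §3]). The partition $\mu(\psi)$ has an odd number of parts, hence at least three. Therefore $\mu(\psi)\preceq\kappa^{\mathbb R}$, and Lemma 6.2 applies. ∎

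## 7. Extremal cusp forms

**Proof of Theorem A(2).** Write $\kappa_N=(b_1,\dots,b_r)$, where $r$ is odd, and put $t=\lfloor\sqrt N\rfloor$. For each $i$, choose a set of indices $J_i\ni i$ whose parts are exactly $1,3,\dots,2t-1$.

Choose distinct finite places $v_0,\dots,v_r\notin T$. By weak approximation there are Hecke characters $\chi_1,\dots,\chi_r$ of order at most $2$, with product $1$, having the following properties.

- They are trivial at all places of $T$.
- At $v_i$, for $i\ge1$, the characters indexed by $J_i$ all equal one character $\xi_i$, and the others differ from $\xi_i$. To arrange product $1$, put a nontrivial character on whichever of $J_i$ and its complement has even size, and the trivial character on the other.
- At $v_0$, the pairs $(\chi_{j,v_0},b_j)$ are distinct. The preceding assignment achieves this unless the part $1$ occurs three times. In that case use the three nontrivial elements of a Klein four-group of characters for those parts, and the trivial character elsewhere.

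Then $\psi=\boxplus_j(\chi_j,b_j)$ is a discrete parameter. Arthur's character $\varepsilon_\psi$ is trivial, since all $b_j$ are odd.

At $v_i$, for $i\ge1$, the parameter $\hat\psi_{v_i}$ is tempered. Choose a member of its packet whose signs alternate along $J_i$. The product of all the signs can be made $1$: reverse the signs on $J_i$ if $t$ is odd, and adjust the single remaining sign if $t$ is even.

By Mœglin's description of Jacquet modules of tempered representations (see [Xu′]), no Jacquet module of this member begins with $\xi_i|\cdot|^x$ for real $x$. The same holds for its Aubert dual, which we take as $\pi_{v_i}$.

At all other places except $v_0$, choose a member of the $L$-packet of $\phi_{\psi_v}$, spherical whenever $\psi_v$ is unramified.

At $v_0$ the parameter is elementary, so every character of its component group occurs in the packet [Xu, §6]. This group equals the global component group. We can therefore choose $\pi_{v_0}$ so that Arthur's multiplicity formula is satisfied. Then $\pi=\bigotimes\pi_v$ occurs in the discrete spectrum and has the required components at $T$.

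Suppose $\pi$ is not cuspidal. Then it embeds in some $\tau_1\times\dots\times\tau_k\rtimes\pi'$ with cuspidal data and $k\ge1$. By [JS] and the classification applied to $\pi'$, we have $\tau_1=\chi_i|\cdot|^x$ for some $i$ and some real $x$. Frobenius reciprocity at $v_i$ contradicts the choice of $\pi_{v_i}$. ∎

**Proof of sharpness in Theorem B.** We adapt the construction of [PSR]. As in [W1, §5], first occurrence is detected by writing Fourier coefficients of theta lifts as periods.

Let $V$ be the sum of $m=2\lceil n/2\rceil$ squares. It is definite at a real place $w$, hence anisotropic. Define an automorphic character $\omega$ of $\mathrm O(V)(\mathbb A)$ as follows.

- For even $n$, take the product of the determinant characters at two places.
- For odd $n$, compose the spinor norm with a nontrivial quadratic character $\xi$ that is trivial at $w$.

If $U\subset V$ has dimension less than $n$, then $\omega$ is nontrivial on $\mathrm O(U^\perp)(\mathbb A)$. For even $n$ this is clear. For odd $n$, the space $U^\perp$ contains a plane. The spinor norms of its rotations are the norms from a quadratic extension that is complex at $w$, and $\xi$ is nontrivial on these.

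On the other hand, $\omega$ is trivial on $\mathrm O(U^\perp)(\mathbb A)$ for some $U$ of dimension $n$. Take $U=V$ for even $n$, and the orthogonal complement of a vector of norm $1$ for odd $n$.

Consider the theta lift of $\omega$ to $\mathrm{Sp}_{2n}$, formed with a Schwartz function $f$. Its Siegel Fourier coefficients are indexed by Gram matrices of tuples $x\in V^n$. If $x$ spans $U$, Witt's theorem gives the coefficient as
$$\int_{\mathrm O(U^\perp)(\mathbb A)\backslash\mathrm O(V)(\mathbb A)}f(h^{-1}x)\int_{[\mathrm O(U^\perp)]}\omega(uh)\,du\,dh.$$
This vanishes if $\dim U<n$, and is nonzero for some $f$ and some $U$ of dimension $n$. So the lift is nonzero.

Its constant term along the highest root subgroup involves only tuples with $x_1=0$, by anisotropy, and so vanishes. Hence the lift is cuspidal. By the unramified theta correspondence [R], any irreducible constituent has exponents $\nu(\mu)$ at almost all places, where $\mu$ has parts $m-1$, $1$ and $2n+1-m$. This partition is $\kappa^{\mathbb R}$. ∎

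**Proof of the corollaries.** For $n\ge2$, the largest part of $\kappa_N$, and of $\kappa_N'$ when it is defined, is $2\lfloor\sqrt N\rfloor-1$. The largest part of $\kappa^{\mathbb R}$ is $2\lfloor n/2\rfloor+1$. Corollary C follows from Theorems A and B.

By strong approximation, cusp forms on congruence quotients of $\mathbb H_n$ come from cuspidal representations over $\mathbb Q$ with $\pi_\infty$ spherical. The Laplace eigenvalue is the real number
$$\frac14\Big(\frac{N^3-N}{24}-\sum z_i^2\Big)\ \ge\ \frac14\Big(\frac{N^3-N}{24}-\sum(\mathrm{Re}\,z_i)^2\Big).$$
Apply (4) with $\varphi(x)=x^2$, using $\sum_{x\in Y(b)}x^2=(b^3-b)/12$. This gives the lower bound $\Lambda_n$ for $\kappa_N$, and $\Lambda_n-\frac1{16}$ for $\kappa_N'$. The forms of Theorem A(2) have eigenvalue exactly $\Lambda_n$. This proves Corollary D. ∎

## References

- [Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.
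- [At] H. Atobe, *Construction of local A-packets*, J. Reine Angew. Math. 790 (2022); arXiv:2012.07232.
- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [Ba] D. Barbasch, *Unipotent representations and the dual pair correspondence*, arXiv:1609.08998.
- [BS] B. Bošnjak, A. Stadler, *Irreducibility of the parabolic induction of essentially Speh representations and a representation of Arthur type over a p-adic field*, arXiv:2504.01226.
- [Du] M. Duflo, *Représentations irréductibles des groupes semi-simples complexes*, Lecture Notes in Math. 497, 1975.
- [DHL] W. Duke, R. Howe, J.-S. Li, *Estimating Hecke eigenvalues of Siegel modular forms*, Duke Math. J. 67 (1992).
- [HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [HJLLZ] A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang, *On Arthur representations and the unitary dual*, arXiv:2410.11806.
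- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).
- [JL] D. Jiang, B. Liu, *On cuspidality of global Arthur packets for symplectic groups*, arXiv:1601.01665. See also *Fourier coefficients and cuspidal spectrum for symplectic groups*, in Geometric Aspects of the Trace Formula, Springer, 2018.
- [JW] D. Jiang, C. Wu, *Periods and $(\chi,b)$-factors of cuspidal automorphic forms of symplectic groups*, Israel J. Math. 225 (2018).
- [KR] S. Kudla, S. Rallis, *A regularized Siegel–Weil formula: the first term identity*, Ann. of Math. 140 (1994).
- [Mí] A. Mínguez, *Sur l'irréductibilité d'une induite parabolique*, J. Reine Angew. Math. 629 (2009).
- [M1] C. Mœglin, *Non nullité de certains relèvements par séries théta*, J. Lie Theory 7 (1997).
- [MR] C. Mœglin, D. Renard, *Paquets d'Arthur des groupes classiques complexes*, arXiv:1604.07328.
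- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge, 1995.
- [PSR] I. Piatetski-Shapiro, S. Rallis, *A new way to get Euler products*, J. Reine Angew. Math. 392 (1988).
- [R] S. Rallis, *Langlands' functoriality and the Weil representation*, Amer. J. Math. 104 (1982).
- [Sa] P. Sarnak, *Notes on the generalized Ramanujan conjectures*, Clay Math. Proc. 4, 2005.
- [Sh] F. Shahidi, *Fourier transforms of intertwining operators and Plancherel measures for GL(n)*, Amer. J. Math. 106 (1984).
- [W1] C. Wu, *Periods and $(\chi,b)$-factors of cuspidal automorphic forms of metaplectic groups*, arXiv preprint, 2020.
- [W2] C. Wu, *Theta correspondence and simple factors in global Arthur parameters*, arXiv:2208.06566.
- [Xu] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).
- [Xu′] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. 154 (2017).
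- [Z] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
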